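# The TAP formula for Bayesian linear regression with an arbitrary prior

Claude

*Autonomous unpublished manuscript*

**Abstract.** Qiu and Sen proved that the log-evidence of Bayesian linear regression is asymptotically the global maximum of the TAP free energy when the prior is uniform on a sphere and the noise is large. Later work removed the noise restriction for that prior. We prove the formula at every noise level for every prior on $\mathbb R^p$ satisfying a fourth-moment bound, with error $O(p^{2/3}\log^{1/3}p)$ in the proportional regime. For i.i.d. priors this proves the conjecture originating with Krzakala, Manoel, Tramel and Zdeborová. For compactly supported i.i.d. priors we also show that global TAP maximizers recover the posterior marginals, as conjectured by Celentano, Fan, Lin and Mei.

## 1. Introduction

### 1.1 The model

Let $\mu$ be a probability measure on $\mathbb R^p$ and let $\Delta>0$. We observe $X$ and
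$$y=X\beta_0+\varepsilon ,$$
where $X\in\mathbb R^{n\times p}$ has i.i.d. $N(0,1/n)$ entries, $\beta_0\sim\mu$, $\varepsilon\sim N(0,\Delta I_n)$, and the three are independent. Write $\varphi_s$ for the density of $N(0,sI_n)$. The evidence is
$$\mathsf p(y|X)=\int\varphi_\Delta(y-X\beta)\,\mu(d\beta)=(2\pi\Delta)^{-n/2}\mathcal Z,$$
where $\mathcal Z$ is the partition function of [1].

Let $\mathcal Q$ be the set of probability measures $Q$ on $\mathbb R^p$ with finite second moment and $D(Q):=\mathrm{KL}(Q\|\mu)<\infty$. Put
$$m_Q=\int\beta\,dQ,\qquad q_Q=\frac{|m_Q|^2}{n},\qquad v_Q=\frac1n\int|\beta-m_Q|^2\,dQ .$$
The Thouless–Anderson–Palmer (TAP) functional and its global maximum are
$$\mathcal T(Q)=-\frac{|y-Xm_Q|^2}{2\Delta}-\frac n2\log\big(2\pi(\Delta+v_Q)\big)-D(Q),\qquad \Phi=\sup_{Q\in\mathcal Q}\mathcal T(Q).$$
Two special cases have been studied.

**Product priors.** If $\mu=P_0^{\otimes p}$, replacing $Q$ by the product of its marginals $Q_j$ preserves $m_Q$ and $v_Q$ and does not increase $D$. Hence
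$$\Phi=\sup_{m,s\in\mathbb R^p}\Big\{-\frac{|y-Xm|^2}{2\Delta}-\frac n2\log\Big(2\pi\Big[\Delta+\frac1n\sum_j(s_j-m_j^2)\Big]\Big)-\sum_j d(m_j,s_j)\Big\}.\tag{1}$$
Here the supremum is over attainable moments, and $d(m_j,s_j)$ is the least relative entropy with respect to $P_0$ of a law with first two moments $m_j,s_j$. Up to sign and rescaling, this is the free energy of [2] in the form given in [5]. Restricting to the open moment domain of [5] does not change the supremum, since one can mix each $Q_j$ with a small amount of $P_0$.

**The spherical prior.** If $\mu$ is uniform on the sphere of radius $\sqrt p$, then $\mathcal T$ reduces, up to a negligible error (Section 4), to the functional of [1]. With $\alpha=n/p$, that functional is
$$f_{\rm TAP}(a)=-\frac{|y-Xa|^2}{2\Delta p}-\frac\alpha2\log\Big(1+\frac{1-|a|^2/p}{\alpha\Delta}\Big)+\frac12\log\Big(1-\frac{|a|^2}p\Big).$$

### 1.2 Previous results

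All the following results assume $n/p\to\alpha\in(0,\infty)$.

* For the spherical prior, Qiu and Sen [1] proved $\log\mathcal Z=p\sup f_{\rm TAP}+o_P(p)$ for large $\Delta$. They named the case of product priors, which they attribute to [2], as the main open problem.
* Yu and Liu [3] extended the spherical result to all $\Delta>0$. Liu and Yu [4] improved the error to $O_P(1)$ and allowed designs with a Marchenko–Pastur-type spectrum. Both papers dominate $f_{\rm TAP}$ by a ridge-regression objective, which is special to spherical and Gaussian priors.
* For compactly supported product priors, Celentano, Fan, Lin and Mei [5] proved, under a nondegeneracy assumption, that some *local* optimizer of (1) gives the log-evidence and the posterior marginals. They state as a conjecture that this holds for the *global* optimizer. They obtain the conjecture for large noise or small $\alpha$, where the problem is convex.

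### 1.3 New results

Assume $n\ge13$ throughout, and put
$$N=n+p,\qquad \mathcal E=(nN\log N)^{1/3}.$$

**Theorem 1.** *Let $\mu$, $p$ and $\Delta>0$ be arbitrary.*

*(a) There is an absolute constant $C$ such that, for all $t\geq 0$,*
$$\mathbb P\Big(\Phi>\log\mathsf p(y|X)+2\log n+3\log\Big(1+\frac{|y|^2}{n\Delta}\Big)+t\Big)\le Ce^{-t}.$$

*(b) If $\mathbb E|\beta_0|^4\le(Kn\Delta)^2$, then*
$$\mathbb E\,\big|\Phi-\log\mathsf p(y|X)\big|\le C_K\,\mathcal E,$$
*where $C_K$ depends only on $K$.*

The prior needs no independence or symmetry. There is no Plefka-type constraint on the supremum, and phase transition points are not excluded. The error is $o(n)$ whenever $p\log p=o(n^2)$.

**Corollary 2.** *Fix any $\Delta>0$ and let $n\asymp p$.*

*(i) If $\mu=P_0^{\otimes p}$ and $P_0$ has a finite fourth moment, then the global supremum (1) differs from $\log\mathsf p(y|X)$ by $O(p^{2/3}\log^{1/3}p)$ in $L^1$.*

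*(ii) For the spherical prior, $\mathbb E|\log\mathcal Z-p\sup f_{\rm TAP}|=O(p^{2/3}\log^{1/3}p)$.*

Part (i) is immediate from Theorem 1(b). It proves the conjecture of [2, 1] in the precise form of [5]. Part (ii) shows that Theorem 1 contains the main theorems of [1] and [3]. For that particular prior the rate in [4] is sharper, and we do not claim that the exponent $2/3$ is optimal.

To describe the maximizers, let $\mathsf i(\gamma)$ be the mutual information between $\beta\sim P_0$ and $\sqrt\gamma\beta+z$, where $z\sim N(0,1)$. Define the replica-symmetric potential and its optimal value by
$$\phi_\Delta(\gamma)=\frac{\Delta\gamma}2+\frac12\log\frac{2\pi}\gamma+\frac{\mathsf i(\gamma)}\alpha,\qquad F(\Delta)=-\min_{\gamma>0}\phi_\Delta(\gamma).$$
The function $F$ is a supremum of affine functions of $\Delta$. The minimizers stay in a compact subset of $(0,\infty)$, locally uniformly in $\Delta$. So $F$ is differentiable at $\Delta$ exactly when the minimizer $\gamma_*$ is unique, and then $F'(\Delta)=-\gamma_*/2$. By convexity this holds for all but countably many $\Delta$.

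**Theorem 3.** *Let $\mu=P_0^{\otimes p}$, with $P_0$ compactly supported and not a point mass. Let $n/p\to\alpha\in(0,\infty)$, and suppose $\phi_\Delta$ has a unique minimizer. Let $\hat Q=\hat Q(X,y)$ be measurable with $\mathcal T(\hat Q)\ge\Phi-o_P(n)$; for example, $\hat Q$ may be a global maximizer. Then, for every measurable $f$ that is bounded on the support of $P_0$,*
$$\frac1p\sum_{j=1}^p\mathbb E\Big(\int f\,d\hat Q_j-\mathbb E[f(\beta_{0j})\mid X,y]\Big)^2\longrightarrow0 .$$
*In particular, $p^{-1}\mathbb E\big|m_{\hat Q}-\mathbb E[\beta_0|X,y]\big|^2\to0$.*

For bounded priors the formula also extends to non-Gaussian designs.

**Theorem 4.** *Let $\mu$ be any prior on $[-B,B]^p$, and let $A^{-1}\le n/p\le A$ and $p\geq2$. Suppose the entries of $X$ are independent, with mean $0$, variance $1/n$ and $\mathbb E(\sqrt nX_{ij})^6\le A$. Then*
$$\mathbb E|\Phi-\log\mathsf p(y|X)|\le C(A,B,\Delta)\,p^{5/6}\log^{2/3}p .$$

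### 1.4 Method and credit

The main difficulty is to exclude spurious maxima of $\mathcal T$ above the log-evidence. We do this by fixing $y$, *independently of $X$*, and showing that $y\mapsto e^{\Phi(X,y)}$ is, on average over $X$ and up to polynomial factors, a sub-probability density. Such a function is unlikely to exceed the true density by much at a point sampled from the true density.

The proof uses Gordon's inequality [8] inside an exponential moment, a device due to Stojnic [9]. Gordon's inequality was applied to this functional in [5], but under the planted law and without exponential moments.

The lower bound is an information-theoretic version of the many-replica argument of Subag [10] and of [1]. It uses a weak Gaussian side channel, as in [11, 12]. Theorem 4 uses Lindeberg's method, as in [14].

The value $\mathcal T(Q)$ depends on $Q$ only through $(m_Q,v_Q,D(Q))\in\mathbb R^{p+2}$, and does so continuously. Every supremum below can therefore be taken over a fixed countable family, and is measurable.

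## 2. The upper bound

We use the following case of Gordon's inequality [8].

> Let $(A_{ij})$ and $(B_{ij})$ be finite centered Gaussian arrays with $\mathbb EA_{ij}A_{kl}\ge\mathbb EB_{ij}B_{kl}$ for all indices, with equality when $i=k$. Then, for any constants $c_{ij}$, the variable $\max_i\min_j(A_{ij}+c_{ij})$ is stochastically dominated by $\max_i\min_j(B_{ij}+c_{ij})$.

For positive integer multiples $q,v$ of $\Delta/n$, define the cell
$$\mathcal C(q,v)=\{Q\in\mathcal Q:\ 0\le q-q_Q\le\Delta/n,\ \ 0\le v-v_Q\le\Delta/n\}.$$
The cells cover $\mathcal Q$. For $\lambda\ge0$, $\gamma>0$ and $h\sim N(0,I_p)$, put
$$G_\lambda(\gamma)=\mathbb E\Big[\Big(\int\exp\Big\{\frac{\sqrt\gamma\langle h,\beta\rangle-\gamma|\beta|^2/2}{1+\lambda}\Big\}\mu(d\beta)\Big)^{1+\lambda}\Big].$$
Note that $G_0=1$. Positive $\lambda$ is needed only for Theorem 3.

**Lemma 5.** *Fix a nonempty cell $\mathcal C=\mathcal C(q,v)$ and let $\tau=\Delta+v$. There is a continuous function $\gamma:\mathbb R^n\to(0,\infty)$ with*
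$$0\le\frac1\tau+\frac{|y|^2/n-(\tau+q)}{(\tau+q)^2}-\gamma(y)\le\frac1{n\tau}\tag{2}$$
*such that, for every deterministic $y$ and every $\lambda\ge0$,*
$$\mathbb E_X\exp\sup_{Q\in\mathcal C}\big[\mathcal T(Q)-\lambda D(Q)\big]\le e\sqrt{1+q/\tau}\,\big(1+\sqrt{\Delta\gamma(y)}\big)\,G_\lambda(\gamma(y))\,\varphi_{\tau+q}(y).\tag{3}$$

*Proof.* By monotone convergence we may take the supremum over a finite subset of $\mathcal C$.

**Step 1: equalizing the norms.** Let $t_Q=\sqrt{n(q-q_Q)}\in[0,\sqrt\Delta]$ and $\tilde m_Q=(m_Q,t_Q)$, so that $|\tilde m_Q|^2=nq$. Let $\tilde X=(X,x)$, where $x\sim N(0,I_n/n)$ is a new independent column. Then
$$\mathbb E_x|y-\tilde X\tilde m_Q|^2=|y-Xm_Q|^2+t_Q^2 .$$
Also $t_Q^2/(2\Delta)\le\frac12$ and $\frac n2\log\frac{\tau}{\Delta+v_Q}\le\frac12$. By Jensen's inequality in $x$, the left side of (3) is at most $e(2\pi\tau)^{-n/2}\,\Xi$, where
$$\Xi=\mathbb E\exp\sup_Q\Big[-\frac{|y-\tilde X\tilde m_Q|^2}{2\Delta}-(1+\lambda)D(Q)\Big].$$

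**Step 2: Gaussian comparison.** Fix $r>0$ and put $\gamma=r^2/n$. Let $z\in\mathbb R$, $g\in\mathbb R^n$ and $\tilde h=(h,h')\in\mathbb R^{p+1}$ be independent standard Gaussians. For $u\in\mathbb R^n$ with $|u|=r$, set
$$A_{Q,u}=\langle u,\tilde X\tilde m_Q\rangle+r\sqrt q\,z,\qquad B_{Q,u}=\sqrt q\langle u,g\rangle+\sqrt\gamma\langle\tilde h,\tilde m_Q\rangle .$$
Then
$$\mathbb EA_{Q,u}A_{Q',u'}-\mathbb EB_{Q,u}B_{Q',u'}=\big(r^2-\langle u,u'\rangle\big)\big(q-\langle\tilde m_Q,\tilde m_{Q'}\rangle/n\big).$$
This is nonnegative, and it vanishes when $Q=Q'$.

Apply Gordon's inequality with $c_{Q,u}=-\langle u,y\rangle-(1+\lambda)D(Q)$, first on finite nets of the sphere and then in the limit. Take exponential moments. With $W=y-\sqrt q\,g$, this gives
$$e^{r^2q/2}\,\mathbb E\exp\sup_Q\big[-r|y-\tilde X\tilde m_Q|-(1+\lambda)D(Q)\big]\le\mathbb Ee^{-r|W|}\cdot\mathbb E\exp\sup_Q\big[\sqrt\gamma\langle\tilde h,\tilde m_Q\rangle-(1+\lambda)D(Q)\big].$$
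Since $-s^2/(2\Delta)\le-rs+\Delta r^2/2$ for every real $s$,
$$\Xi\le e^{\Delta r^2/2}\,\mathbb Ee^{-r|W|}\cdot\mathbb E\exp\sup_Q\Big[\sqrt\gamma\langle\tilde h,\tilde m_Q\rangle-\frac{r^2q}2-(1+\lambda)D(Q)\Big].\tag{4}$$

**Step 3: eliminating $Q$.** We have $nq=\int|\beta|^2dQ-nv_Q+t_Q^2$. Therefore
$$\sqrt\gamma\langle\tilde h,\tilde m_Q\rangle-\frac{r^2q}2=\int\Big(\sqrt\gamma\langle h,\beta\rangle-\frac\gamma2|\beta|^2\Big)dQ+\Big(\sqrt\gamma\,t_Qh'-\frac\gamma2t_Q^2\Big)+\frac{r^2v_Q}2 .$$
We bound the contributions of the three terms to (4) separately, using the independence of $h$ and $h'$.

* By the Gibbs variational principle, the first term together with $-(1+\lambda)D(Q)$ contributes a factor at most $G_\lambda(\gamma)$.
* The second contributes at most
$$\mathbb E\sup_{0\le s\le\sqrt{\Delta\gamma}}e^{sh'-s^2/2}=\int_{\mathbb R}\sup_{0\le s\le\sqrt{\Delta\gamma}}\frac{e^{-(x-s)^2/2}}{\sqrt{2\pi}}\,dx=1+\sqrt{\frac{\Delta\gamma}{2\pi}} .$$
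* The third contributes at most $e^{r^2v/2}$.

Hence
$$\Xi\le(1+\sqrt{\Delta\gamma})\,G_\lambda(\gamma)\,\mathbb Ee^{\tau r^2/2-r|W|}.\tag{5}$$

**Step 4: choosing $r$.** Tilt the law $N(y,qI_n)$ of $W$ by $\varphi_\tau(W)$. The normalizing constant is $\varphi_{\tau+q}(y)$, and the tilted law is
$$N\Big(\frac{\tau y}{\tau+q},\,\sigma^2I_n\Big),\qquad\sigma^2=\frac{\tau q}{\tau+q}<\tau .$$
Write $\tilde{\mathbb E}$ for expectation under this law. Completing the square gives
$$(2\pi\tau)^{-n/2}\,\mathbb Ee^{\tau r^2/2-r|W|}=\varphi_{\tau+q}(y)\,\tilde{\mathbb E}\,e^{(|W|-\tau r)^2/(2\tau)}.$$

Choose $r=\tilde{\mathbb E}|W|/\tau$ and $\gamma(y)=r^2/n$, and let $\xi=|W|-\tilde{\mathbb E}|W|$. The norm is $1$-Lipschitz, so Gaussian concentration gives $\tilde{\mathbb E}e^{s\xi}\le e^{s^2\sigma^2/2}$ for all real $s$. With $z\sim N(0,1)$ independent of $\xi$,
$$\tilde{\mathbb E}e^{\xi^2/(2\tau)}=\mathbb E_z\tilde{\mathbb E}e^{z\xi/\sqrt\tau}\le(1-\sigma^2/\tau)^{-1/2}=\sqrt{1+q/\tau}.$$
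Together with Step 1 and (5), this proves (3).

Finally,
$$n\tau^2\gamma(y)=\frac{\tau^2|y|^2}{(\tau+q)^2}+n\sigma^2-\tilde{\mathbb E}\xi^2,$$
and $0\le\tilde{\mathbb E}\xi^2\le\sigma^2\le\tau$. This proves (2). ∎

**Proposition 6.** *Let $\omega(y)=(1+|y|^2/(n\Delta))^{-3}$. For an absolute constant $C$,*
$$\int_{\mathbb R^n}\omega(y)\,\mathbb E_Xe^{\Phi(X,y)}\,dy\le Cn^2 .$$

*Proof.* Consider the cell with $(q,v)=(i\Delta/n,j\Delta/n)$, and put $s=1+(i+j)/n$. Then $\tau+q=s\Delta$ and $1+q/\tau\le s$.

By (2), $\int\gamma\,\varphi_{s\Delta}\le1/\tau$, so $\int(1+\sqrt{\Delta\gamma})^2\varphi_{s\Delta}\le4$. Since $n\ge13$,
$$\int\omega^2\varphi_{s\Delta}\le s^{-6}\,\mathbb E(n/\chi_n^2)^6\le Cs^{-6}.$$
By Lemma 5 with $\lambda=0$ and Cauchy–Schwarz, the cell contributes at most $Cs^{-5/2}$. The result follows because $\sum_{i,j\ge1}(1+(i+j)/n)^{-5/2}\le\frac43n^2$. ∎

**Proof of Theorem 1(a).** Let $(X',y')$ be any pair such that $X'$ has the law of $X$ and $y'$ has a conditional density $\mathsf p'(\cdot|X')$. For every measurable $H\ge0$,
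$$\mathbb E\,\frac{H(X',y')}{\mathsf p'(y'|X')}\le\int\mathbb E_XH(X,y)\,dy.\tag{6}$$
Take $H=\omega e^\Phi$. Proposition 6 and Markov's inequality give
$$\mathbb P\big(\Phi(X',y')>\log\mathsf p'(y'|X')+2\log n-\log\omega(y')+t\big)\le Ce^{-t}.\tag{7}$$
Theorem 1(a) is the case $(X',y')=(X,y)$. ∎

In (7), the law of $y'$ need not match the prior or the noise level used to define $\Phi$. Section 5 uses this freedom.

## 3. The lower bound

In this section $C$ depends only on $K$. We write $I$ for mutual information and $\mathrm H$ for entropy.

**Proposition 7.** *Assume $\mathbb E|\beta_0|^4\le(Kn\Delta)^2$ and $\mathcal E\le n$. Let $f:\mathbb R\to[-1,1]$ be measurable. On an enlarged probability space there are data $\mathcal Y$, which include $(X,y)$, and a $\mathcal Y$-measurable $Q^\circ\in\mathcal Q$ such that*
$$\mathbb E\,\mathcal T(Q^\circ)\ge\mathbb E\log\mathsf p(y|X)-C\mathcal E\tag{8}$$
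*and, almost surely,*
$$\big|m_{Q^\circ}-\mathbb E[\beta_0|\mathcal Y]\big|\le\sqrt\Delta\,N^{-3/2},\qquad\max_j\Big|\int f\,dQ_j^\circ-\mathbb E[f(\beta_{0j})|\mathcal Y]\Big|\le N^{-2}.\tag{9}$$

*Proof.* Dividing $\beta_0$, $\varepsilon$ and $y$ by $\sqrt\Delta$ shifts $\mathcal T$ and $\log\mathsf p$ by the same constant. So assume $\Delta=1$. Then
$$\mathbb E\log\mathsf p(y|X)=-\frac n2\log(2\pi e)-I(\beta_0;X,y),\tag{10}$$
and the mutual information is at most $\frac n2\log(1+K)$. We will use the standard bound $\mathrm H(J)\le C+\log(1+\mathbb E|J|)$ for integer-valued $J$.

**Step 1: side information.** Let $L=\lfloor|\beta_0|^2\rfloor$. Let $\zeta_t=t\beta_0+\mathsf B_t$, where $\mathsf B$ is an independent Brownian motion in $\mathbb R^p$. Define
$$\mathcal Y_t=(X,y,L,(\zeta_s)_{s\le t}),\qquad\Sigma_t=\operatorname{Cov}(\beta_0|\mathcal Y_t),\qquad M(t)=\mathbb E\operatorname{tr}\Sigma_t .$$
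The function $M$ is nonnegative and nonincreasing, and $M(0)\le Kn$.

Conditionally on $\mathcal Y_t$, the best affine estimator of $\beta_0$ from $\zeta_{t+s}-\zeta_t$ has mean squared error $\operatorname{tr}[\Sigma_t(I_p+s\Sigma_t)^{-1}]$. Hence
$$M(t)-M(t+s)\ge s\,\mathbb E\operatorname{tr}\big[\Sigma_t^2(I_p+s\Sigma_t)^{-1}\big].$$
Letting $s\downarrow0$ gives $-M'(t)\ge\mathbb E\|\Sigma_t\|_F^2$ for almost every $t$. So there is a deterministic $t\le\mathcal E/n$ with
$$\mathbb E\|\Sigma_t\|_F^2\le Kn^2/\mathcal E.\tag{11}$$

Set $\mathcal Y=\mathcal Y_t$ and $m=\mathbb E[\beta_0|\mathcal Y]$. The observations $(X,y)$, $L$ and $\zeta$ are conditionally independent given $\beta_0$. Therefore
$$I(\beta_0;\mathcal Y)\le I(\beta_0;X,y)+\mathrm H(L)+\frac t2\mathbb E|\beta_0|^2\le I(\beta_0;X,y)+C\mathcal E.\tag{12}$$

**Step 2: the trial measure.** Let $S$ be the discrete, $\mathcal Y$-measurable statistic consisting of $L$ and the $2p$ integers $\lfloor N^2m_j\rfloor$ and $\lfloor N^2\mathbb E[f(\beta_{0j})|\mathcal Y]\rfloor$. Then $\mathrm H(S)\le CN\log N$. Define
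$$Q^\circ=\operatorname{Law}(\beta_0\mid S),\qquad a=m_{Q^\circ},\qquad v=v_{Q^\circ}.$$
The tower property gives (9). Moreover,
$$\mathbb ED(Q^\circ)=I(\beta_0;S)=I(\beta_0;\mathcal Y)-I(\beta_0;\mathcal Y\mid S).\tag{13}$$

**Step 3: replicas.** Let $k=\lceil N\log N/\mathcal E\rceil\le2N\log N/\mathcal E$. Given $\mathcal Y$, draw $\beta^1,\dots,\beta^k$ independently from $\operatorname{Law}(\beta_0|\mathcal Y)$. Conditional independence, data processing and the chain rule give
$$kI(\beta_0;\mathcal Y|S)\ge I(\beta^{1:k};\mathcal Y|S)\ge I(\beta^{1:k};X|S)\ge I(\beta^{1:k},S;X)-\mathrm H(S).\tag{14}$$

Let $V$ be the $p\times k$ matrix with columns $\beta^l-a$, and let $R=V^\top V/n$. For fixed $V$ and an independent copy $X'$ of $X$,
$$\mathbb E_{X'}e^{-\|X'V\|_F^2/2}=\det(I_k+R)^{-n/2}.$$
Apply the Gibbs variational inequality to the conditional law of $X$ given $(\beta^{1:k},S)$. This yields
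$$I(\beta^{1:k},S;X)\ge-\frac k2\,\mathbb E|X(\beta_0-a)|^2+\frac n2\,\mathbb E\log\det(I_k+R).\tag{15}$$

For $x,v\ge0$ we have $\log(1+x)\ge\log(1+v)+\frac{x-v}{1+v}-\frac12(x-v)^2$. Apply this to the eigenvalues of $R$. Since $\mathbb E[\operatorname{tr}R|S]=kv$, the linear term has mean zero, and
$$\frac1k\mathbb E\log\det(I_k+R)\ge\mathbb E\log(1+v)-\frac1{2k}\mathbb E\|R-vI_k\|_F^2 .\tag{16}$$

To bound the last term, put $\tilde\Sigma=\Sigma_t+(m-a)(m-a)^\top$ and $\Gamma=\mathbb E\|\tilde\Sigma\|_F^2$. By (9) and (11), $\Gamma\le Cn^2/\mathcal E$. Each off-diagonal entry of $R$ has second moment $\Gamma/n^2$.

For the diagonal entries, write
$$nR_{11}-(L-|a|^2)=(|\beta^1|^2-L)-2\langle a,\beta^1-a\rangle,$$
where $0\le|\beta^1|^2-L<1$. The variable $L-|a|^2$ is $S$-measurable, and $v=\mathbb E[R_{11}|S]$. Therefore
$$n^2\,\mathbb E(R_{11}-v)^2\le2+8\,\mathbb E\,a^\top\tilde\Sigma a\le2+8Kn\sqrt\Gamma .$$
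Combining the two estimates,
$$\frac nk\,\mathbb E\|R-vI_k\|_F^2\le C\Big(1+\frac n{\sqrt{\mathcal E}}+\frac{kn}{\mathcal E}\Big)\le C\mathcal E,$$
where the last step uses $\mathcal E^3=nN\log N\ge n^2$. Also $\mathrm H(S)/k\le C\mathcal E$. So (14)–(16) give
$$I(\beta_0;\mathcal Y|S)\ge-\frac12\mathbb E|X(\beta_0-a)|^2+\frac n2\mathbb E\log(1+v)-C\mathcal E.\tag{17}$$

**Step 4: the residual.** Conditioning on $\mathcal Y$ in the cross term gives
$$n=\mathbb E|y-X\beta_0|^2=\mathbb E|y-Xa|^2+\mathbb E|X(\beta_0-a)|^2-2\,\mathbb E\langle y-Xa,X(m-a)\rangle .$$
By (9), the last expectation has absolute value at most
$$N^{-3/2}\,\mathbb E\big[\|X\|_F(|y|+\|X\|_F|a|)\big]\le CN^{-3/2}p\sqrt n\le C .$$
Insert this identity, (12), (13) and (17) into the definition of $\mathcal T(Q^\circ)$. The terms $\frac n2\mathbb E\log(1+v)$ cancel, leaving
$$\mathbb E\,\mathcal T(Q^\circ)\ge-\frac n2\log(2\pi e)-I(\beta_0;X,y)-C\mathcal E .$$
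By (10), this is (8). ∎

**Proof of Theorem 1(b).** Put $U=\Phi-\log\mathsf p(y|X)$. Part (a) and $\mathbb E|y|^2\le(1+K)n\Delta$ give $\mathbb EU_+\le C\log n\le C\mathcal E$.

If $\mathcal E\le n$, Proposition 7 gives $\mathbb EU\ge-C\mathcal E$. If $\mathcal E>n$, the same bound follows from $\log\mathsf p\le-\frac n2\log(2\pi\Delta)$ and $\mathbb E\mathcal T(\mu)\ge-\frac n2\log(2\pi\Delta)-Cn$. Finally, $\mathbb E|U|=2\mathbb EU_+-\mathbb EU$. ∎

## 4. The spherical prior

**Proof of Corollary 2(ii).** Here $v_Q=(p-|m_Q|^2)/n$. Let $J(r)$ be the least value of $D(Q)$ subject to $m_Q=a$, where $r=|a|/\sqrt p<1$. By rotation we may take $a$ along the first axis.

The minimizer is the tilt of $\mu$ by $e^{\kappa t}$, where $t=\beta_1/\sqrt p$ and $\kappa\ge0$ is chosen so that $t$ has mean $r=r(\kappa)$. Under this tilt, $dJ/dr=\kappa$ and $r'(\kappa)=\operatorname{Var}(t)\ge0$.

The density of $t$ is proportional to $e^{\kappa t}(1-t^2)^{(p-3)/2}$. Integration by parts gives $\kappa(1-r^2-r')=(p-1)r$. Put
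$$\psi=r-\kappa r'=pr-\kappa(1-r^2).$$
Differentiating gives $(\kappa^{p-1}\psi)'=2\kappa^prr'\ge0$. Hence $0\le\psi\le r$, which is the classical estimate $(p-1)r\le\kappa(1-r^2)\le pr$. Integrating it,
$$J(r)\le-\frac p2\log(1-r^2)\le\frac p{p-1}J(r).$$

Let $\Psi=\Phi+\frac n2\log(2\pi\Delta)$. The first two terms of $f_{\rm TAP}$ are nonpositive, so
$$\frac p{p-1}\Psi\le p\sup f_{\rm TAP}\le\Psi\le0 .$$
Testing with $Q=\mu$ shows that $\mathbb E|\Psi|=O(p)$. Thus $\mathbb E|\Psi-p\sup f_{\rm TAP}|=O(1)$, and Theorem 1(b) completes the proof. ∎

## 5. Global maximizers

Assume the hypotheses of Theorem 3. We use one further published result, the replica-symmetric formula: for every $\Delta>0$,
$$n^{-1}\log\mathsf p(y|X)\longrightarrow F(\Delta)\quad\text{in probability}.\tag{18}$$
This is [6, Theorems 1 and 6], after rescaling the design from variance $1/p$ to variance $1/n$. See also [7], and [5, Section 2.1] for this parametrization.

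Put
$$s_0=\alpha^{-1}\int\beta^2\,dP_0>0,\qquad v_*=1/\gamma_*-\Delta,\qquad\gamma_Q=1/(\Delta+v_Q).$$
Call a random $Q\in\mathcal Q$ *near-optimal* if $\mathcal T(Q)\ge\Phi-o_P(n)$. It need not be a function of $(X,y)$. By Theorem 1 and (18), a near-optimal $Q$ satisfies $\mathcal T(Q)/n\to F(\Delta)$. Limits of random variables in this section are in probability.

**Lemma 8.** *If $Q$ is near-optimal, then $q_Q+v_Q\to s_0$ and $D(Q)\ge p\,\mathsf i(\gamma_Q)-o_P(n)$.*

*Proof.* For a product prior, $G_\lambda(\gamma)=g_\lambda(\gamma)^p$, where $g_\lambda$ is the same expression with $p=1$. The function $-\log g_\lambda$ is Gallager's function [13] for the scalar Gaussian channel.

Since $P_0$ has compact support, $g$ is smooth in $(\lambda,\gamma)\in[0,1]\times(0,\infty)$. Let $P_h$ be the tilt of $P_0$ by $e^{\sqrt\gamma h\beta-\gamma\beta^2/2}$, with normalizing constant $Z(h)$. Then $Z$ is the density of the channel output relative to $N(0,1)$, and $P_h$ is the posterior. Hence
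$$\partial_\lambda g_\lambda(\gamma)\big|_{\lambda=0}=-\mathbb E\big[Z(h)\,\mathrm{KL}(P_h\|P_0)\big]=-\mathsf i(\gamma).$$
It follows that, for $\lambda\in[0,1]$ and $\gamma$ in a compact subset of $(0,\infty)$,
$$G_\lambda(\gamma)\le\exp\{p(-\lambda\,\mathsf i(\gamma)+C\lambda^2)\}.\tag{19}$$

Fix $\delta>0$, and then a sufficiently small $\eta\in(0,\delta)$. Define
$$\Omega=\{y:\ \big||y|^2/n-\Delta-s_0\big|\le\eta\},$$
$$\mathcal B=\{Q\in\mathcal Q:\ |q_Q+v_Q-s_0|>3\eta\ \text{ or }\ D(Q)\le p(\mathsf i(\gamma_Q)-\delta)\}.$$
We claim that, for some $c>0$ and all large $n$,
$$\int_\Omega\mathbb E_X\exp\sup_{Q\in\mathcal B}\mathcal T(Q)\,dy\le e^{-cn}.\tag{20}$$
There are $O(n^2)$ nonempty cells. On them $q$ and $v$ are bounded, and so is $\gamma(y)$ for $y\in\Omega$. It therefore suffices to show that each cell contributes an exponentially small amount, uniformly over cells.

*Cells with $|q+v-s_0|>2\eta$.* Apply (3) with $\lambda=0$. The integral $\int_\Omega\varphi_{\Delta+q+v}$ is exponentially small by the chi-squared tail bound.

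*Cells with $|q+v-s_0|\le2\eta$.* For large $n$, an element of $\mathcal B$ in such a cell must satisfy the second condition defining $\mathcal B$. For $y\in\Omega$, (2) gives
$$|\gamma(y)-\gamma_Q|\le3\eta/\Delta^2+O(1/n).$$
For small $\eta$, the value $\gamma(y)$ therefore lies in a fixed compact subset of $(0,\infty)$, and $D(Q)\le p(\mathsf i(\gamma(y))-\delta/2)$. So
$$\mathcal T(Q)\le\mathcal T(Q)-\lambda D(Q)+\lambda p\big(\mathsf i(\gamma(y))-\delta/2\big).$$
By (3) and (19), the cell contributes at most $C\exp\{p(-\lambda\delta/2+C\lambda^2)\}$. A small fixed $\lambda>0$ proves (20).

We have $\mathbb P(y\in\Omega)\to1$. By (6), (20) and Markov's inequality,
$$\sup_{\mathcal B}\mathcal T\le\log\mathsf p(y|X)-cn/2$$
with probability tending to one. So a near-optimal $Q$ lies outside $\mathcal B$ with probability tending to one. Since $\delta$ was arbitrary, the lemma follows. ∎

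**Lemma 9.** *If $Q$ is near-optimal, then $v_Q\to v_*$ and $|m_Q-\beta_0|^2/n\to v_*$.*

*Proof.* Put $u=(y-Xm_Q)/\Delta$. We keep $Q$ fixed and perturb either the data or the functional by a parameter $\theta$. Let $\mathcal T^\theta$ be the resulting value.

In each of the four cases below, (7) and (18) give, for each fixed small $\theta$,
$$\mathcal T^\theta/n\le \Lambda(\theta)+o_P(1).$$
Here $\Lambda$ is deterministic and differentiable at $0$, and $\Lambda(0)=F(\Delta)=\lim\mathcal T^0/n$. In each case the explicit formula for $\mathcal T^\theta$ also gives $\sup_{|\theta|\le1/2}|\partial_\theta^2\mathcal T^\theta|=O_P(n)$. Apply Taylor's formula at $\pm\theta$, let $n\to\infty$, and then let $\theta\downarrow0$. This shows that
$$n^{-1}\partial_\theta\mathcal T^\theta\big|_{\theta=0}\to\Lambda'(0).$$

*(i) Replace $\Delta$ by $(1+\theta)\Delta$ in the functional only.* Here $\Lambda$ is constant, and the derivative is $\frac\Delta2(|u|^2-n\gamma_Q)$. Thus $|u|^2/n-\gamma_Q\to0$. Combining this with Lemma 8,
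$$F(\Delta)=\frac{\mathcal T(Q)}n+o_P(1)\le-\phi_\Delta(\gamma_Q)+o_P(1).$$
The minimizer of $\phi_\Delta$ is unique, so $\gamma_Q\to\gamma_*$. Hence $v_Q\to v_*$ and $q_Q\to s_0-v_*$.

*(ii) Replace $y$ by $(1+\theta)y$.* Here $\Lambda(\theta)=F(\Delta)-\log(1+\theta)$. Thus $\langle u,y\rangle/n\to1$.

*(iii) Replace $y$ by $y+\theta\varepsilon$.* Here $\Lambda(\theta)=F((1+\theta)^2\Delta)$. Thus $\langle u,\varepsilon\rangle/n\to\Delta\gamma_*$. Together with (ii), this gives
$$\langle u,X\beta_0\rangle/n\to1-\Delta\gamma_*=\gamma_*v_* .$$

*(iv) Rotate signal and noise.* Let $b=|\beta_0|/\sqrt n$, so that $b^2\to s_0$. On the event $b=0$, whose probability tends to zero, make no change. Otherwise put $g=X\beta_0/b$ and $w=\varepsilon/\sqrt\Delta$. Given $\beta_0$, these are independent standard Gaussian vectors, and they are independent of the restriction of $X$ to $\beta_0^\perp$. Define
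$$g^\theta=g\cos\theta+w\sin\theta,\qquad w^\theta=w\cos\theta-g\sin\theta,$$
$$X^\theta=X+\frac{b\,(g^\theta-g)\beta_0^\top}{|\beta_0|^2},\qquad y^\theta=X^\theta\beta_0+\sqrt\Delta\,w^\theta .$$
Then $(X^\theta,y^\theta)$ has the law of $(X,y)$, so $\Lambda$ is constant.

Let $\varrho=\langle\beta_0,\beta_0-m_Q\rangle/n$, which is bounded. We have
$$y^\theta-X^\theta m_Q=y-Xm_Q+\frac\varrho b(g^\theta-g)+\sqrt\Delta\,(w^\theta-w).$$
The derivative of $\mathcal T^\theta$ at zero is therefore
$$\frac{\Delta\langle u,X\beta_0\rangle-\varrho\langle u,\varepsilon\rangle}{b\sqrt\Delta}.$$
This is $o_P(n)$, so (iii) gives $\varrho\to v_*$. Finally,
$$|m_Q-\beta_0|^2/n=2\varrho-b^2+q_Q\to v_* .\qquad∎$$

**Proof of Theorem 3.** We may assume $|f|\le1$. Take $\mathcal Y$ and $Q^\circ$ from Proposition 7. By (8) and Theorem 1, the nonnegative variable $\Phi-\mathcal T(Q^\circ)$ has mean $o(n)$. So Lemma 9 applies to both $Q^\circ$ and $\hat Q$.

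Let $m=\mathbb E[\beta_0|\mathcal Y]$. Since $\hat Q$ is $\mathcal Y$-measurable,
$$\mathbb E|m_{\hat Q}-m|^2=\mathbb E|m_{\hat Q}-\beta_0|^2-\mathbb E|m-\beta_0|^2 .$$
By Lemma 9, (9) and bounded convergence, both terms on the right equal $nv_*+o(n)$. Hence $|m_{\hat Q}-m_{Q^\circ}|^2/n\to0$.

Now let $\bar Q=\bigotimes_j\bar Q_j$, where $\bar Q_j=(\hat Q_j+Q_j^\circ)/2$. Its mean is $(m_{\hat Q}+m_{Q^\circ})/2$, and
$$v_{\bar Q}=\frac{v_{\hat Q}+v_{Q^\circ}}2+\frac{|m_{\hat Q}-m_{Q^\circ}|^2}{4n}\to v_* .$$
For each $j$, Pinsker's inequality gives
$$\tfrac12\mathrm{KL}(\hat Q_j\|P_0)+\tfrac12\mathrm{KL}(Q_j^\circ\|P_0)-\mathrm{KL}(\bar Q_j\|P_0)=\tfrac12\mathrm{KL}(\hat Q_j\|\bar Q_j)+\tfrac12\mathrm{KL}(Q_j^\circ\|\bar Q_j)\ge\tfrac12\mathrm{TV}(\hat Q_j,Q_j^\circ)^2 .$$
Also $D(Q)\ge\sum_j\mathrm{KL}(Q_j\|P_0)$ for every $Q$, and the first term of $\mathcal T$ is concave in $m_Q$. Therefore
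$$\Phi\ge\mathcal T(\bar Q)\ge\frac{\mathcal T(\hat Q)+\mathcal T(Q^\circ)}2+\frac12\sum_j\mathrm{TV}(\hat Q_j,Q_j^\circ)^2-o_P(n).$$
Near-optimality now forces $p^{-1}\sum_j\mathrm{TV}(\hat Q_j,Q_j^\circ)^2\to0$. By (9) and bounded convergence,
$$\frac1p\sum_j\mathbb E\Big(\int f\,d\hat Q_j-\mathbb E[f(\beta_{0j})|\mathcal Y]\Big)^2\to0 .$$
Since $\hat Q$ is a function of $(X,y)$, Jensen's inequality conditionally on $(X,y)$ completes the proof. ∎

## 6. Non-Gaussian designs

**Proof of Theorem 4.** Rescale so that $\Delta=1$. Constants may depend on $A$, $B$ and the original $\Delta$.

**Smoothing.** Choose a $p^{-3/2}$-net $\mathcal N$ of the cube with $\log|\mathcal N|\le Cp\log p$, and a map rounding each point of the cube to a nearest net point. For $a\in\mathcal N$, let $\psi(a)$ be the supremum of $-\frac n2\log(2\pi(1+v_Q))-D(Q)$ over those $Q$ whose mean rounds to $a$. Set $\psi(a)=-\infty$ if there are none. For $b\ge1$, define
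$$\Phi_b=\frac1b\log\sum_{a\in\mathcal N}\exp\Big\{b\Big(\psi(a)-\frac12|y-Xa|^2\Big)\Big\}.$$
Rounding changes $|y-Xm_Q|^2$ by at most $Cp^{-3/2}\|X\|_F(|\varepsilon|+\sqrt p\|X\|_F)$, which has bounded mean. So for both the given design and the Gaussian design,
$$\mathbb E|\Phi-\Phi_b|\le C(1+b^{-1}p\log p).\tag{21}$$

**Derivatives.** Fix $\beta_0$ and $\varepsilon$, and put $\rho_i(a)=\varepsilon_i+\sum_jX_{ij}(\beta_{0j}-a_j)$. Both $\log\mathsf p(y|X)$ and $\Phi_b$ have the form
$$U=\frac1c\log\int e^{-c\sum_i\rho_i(a)^2/2}\,\nu(da),$$
with $c=1$ and $c=b$ respectively. In each case $\nu$ is a finite measure on the cube that does not depend on $X$.

Write $\langle\cdot\rangle$ for the associated Gibbs average, $\ell=-\rho_i^2/2$, and primes for derivatives in $X_{ij}$. Then $|\ell'|\le C|\rho_i|$, $|\ell''|\le C$ and $\ell'''=0$. We have
$$U'=\langle\ell'\rangle,\qquad U''=\langle\ell''\rangle+c\operatorname{Var}(\ell'),\qquad U'''=3c\operatorname{Cov}(\ell',\ell'')+c^2\big\langle(\ell'-\langle\ell'\rangle)^3\big\rangle .$$
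Thus $|U^{(k)}|\le Cb^{k-1}(1+\langle|\rho_i|^3\rangle)^{k/3}$ for $k=1,2,3$.

Let $\langle\cdot\rangle_{-i}$ be the Gibbs average with row $i$ removed. The weight $e^{-c\rho_i^2/2}$ decreases in $|\rho_i|$, so Chebyshev's association inequality gives
$$\langle|\rho_i|^3\rangle\le\langle|\rho_i|^3\rangle_{-i}\le C\big(|X_{ij}|^3+\langle|\rho_i^0|^3\rangle_{-i}\big),$$
where $\rho_i^0$ is $\rho_i$ with $X_{ij}$ set to zero. Given $\beta_0$, the measure $\langle\cdot\rangle_{-i}$ is independent of row $i$ and of $\varepsilon_i$. The fourth moment of $\rho_i^0(a)$ is bounded uniformly in $a$ and $\beta_0$. Hence $\mathbb E\langle|\rho_i^0|^3\rangle_{-i}\le C$. This remains true when any subset of the entries is replaced by Gaussians.

**Replacement.** Let $\chi(x)=\sqrt{1+x^2}$, whose first three derivatives are bounded. The estimates above give
$$\big|\partial_{X_{ij}}^3\chi(\Phi_b-\log\mathsf p)\big|\le Cb^2(1+|X_{ij}|^3+Y_{ij}),$$
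where $Y_{ij}$ does not depend on $X_{ij}$ and $\mathbb EY_{ij}\le C$.

Replace the entries by Gaussians one at a time, expanding to second order around $X_{ij}=0$. The first two moments match, so each replacement changes $\mathbb E\chi(\Phi_b-\log\mathsf p)$ by at most $Cb^2n^{-3/2}$. There are $np$ replacements. Using $|x|\le\chi(x)\le1+|x|$, (21) and Theorem 1(b),
$$\mathbb E|\Phi-\log\mathsf p|\le C\big(p^{2/3}\log^{1/3}p+b^{-1}p\log p+b^2\sqrt p\big).$$
Taking $b=\max\{1,p^{1/6}\log^{1/3}p\}$ proves the theorem. ∎
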